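\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rmod}{mod}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\lead}{in}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\kk}{\Bbbk}
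\newcommand{\Si}{\mathfrak S}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sEnd}{\mathcal E\!\mathit{nd}\,}
\newcommand{\sHom}{\mathcal H\!\mathit{om}}

\begin{document}

\title[Schur algebras and Hilbert schemes]{Generalized Schur algebras and Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the derived McKay correspondence for Hilbert schemes of points on smooth surfaces in every characteristic, and for the plane over the integers. The wreath product of Bridgeland--King--Reid and Haiman is replaced by a generalized Schur algebra. We also prove Koszul duality for generalized Schur algebras of zigzag type, and deduce that every block of a symmetric group is derived equivalent to an Ext-algebra on a Hilbert scheme.
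\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be an algebraically closed field of characteristic $p\geq 0$, and let $n\geq d$. If $d!\neq0$ in $\F$, the classical Schur algebra $S(n,d)$ of \cite{Green} is Morita equivalent to the group algebra $\F\Si_d$. If $0<p\leq d$, the group algebra has infinite global dimension, while that of $S(n,d)$ stays finite. For any algebra $A$, the generalized Schur algebra
$$
S^A(n,d):=\big(M_n(A)^{\otimes d}\big)^{\Si_d}
$$
is the corresponding replacement for the wreath product $A^{\otimes d}\rtimes\Si_d$.

For a superalgebra $Z$ there is a subtler integral form $T^Z(n,d)$, which goes back to Turner \cite{Tu} and was developed in \cite{EK1,KM1,KM2}. When $Z$ is a zigzag superalgebra, it describes the blocks of symmetric groups up to derived equivalence \cite{EK2}. Kleshchev and Weinschelbaum \cite{KW1} proved a good filtration theorem for generalized Schur algebras, with Ringel and Koszul duality as the intended applications, and treated Ringel duality in the extended zigzag case in \cite{KW2}. In this paper we establish Koszul duality. The dual algebras turn out to govern Hilbert schemes.

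Let $X$ be a smooth irreducible quasi-projective surface over $\F$. Denote by $X^{(d)}$ its symmetric power and by $X^{[d]}$ its Hilbert scheme of $d$ points. For $p=0$, the theorems of Bridgeland--King--Reid \cite{BKR} and Haiman \cite{H1,H2} identify $D^b(\coh X^{[d]})$ with the derived category of $\Si_d$-equivariant coherent sheaves on $X^d$. For $0<p\leq d$ this is false, since the equivariant category has infinite homological dimension. The versions in positive characteristic that we know of, such as \cite{BK,BFG,We}, require $p$ to be large. Our main result covers all $p$. Let $\cS(n,d)$ be the sheaf of algebras on $X^{(d)}$ whose sections over $U^{(d)}$, for $U\subseteq X$ affine open, are $S^{\F[U]}(n,d)$.

\begin{MainTheorem}
Let $n\geq d$, and let $p$ be arbitrary.
\begin{enumerate}
\item[{\rm (i)}] There is an equivalence $D^b(\coh X^{[d]})\simeq D^b(\coh \cS(n,d))$.
\item[{\rm (ii)}] Suppose that $X$ is projective over an affine variety and has a tilting bundle with endomorphism algebra $A$. Then $X^{[d]}$ has a tilting bundle with endomorphism algebra $S^A(n,d)$. In particular,
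$$D^b(\coh X^{[d]})\simeq D^b(\rmod S^A(n,d)).$$
\item[{\rm (iii)}] The Hilbert scheme of $d$ points of $\Aff^2_\Z$ has a tilting bundle with endomorphism ring $S^{\Z[x,y]}(n,d)$.
\end{enumerate}
\end{MainTheorem}

The proof has two ingredients. The first is Theorem~\ref{TKoszul}: if $Z$ is a Koszul ring concentrated in degrees $0,1,2$, with Koszul dual $A$, then $T^Z(n,d)$ and $S^A(n,d)$ are Koszul dual over their common degree zero part. Turner's integral form is exactly what makes the Koszul complex exact in small characteristic. The second is Theorem~\ref{TCM}, a Cohen--Macaulay property of Rees algebras. It shows that Haiman's Procesi bundle of rank $d!$ exists over $\Z$, and that its invariants under all Young subgroups are vector bundles too.

Combining these results with \cite{EK2}, we obtain a geometric model for blocks of arbitrary defect. Every weight $d$ block of a symmetric group in characteristic $p$ is derived equivalent to an Ext-algebra on $X^{[d]}$, where $X$ is the minimal resolution of the singularity of type $A_{p-1}$; see Corollary~\ref{CBlocks}. The characteristic zero prototype, with wreath products of zigzag algebras, is due to Cautis and Licata \cite{CL}.

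The proof of Theorem~\ref{TCM} is elementary, but its ideas have geometric sources. The leading terms in Theorem~\ref{TLead} are modelled on the cells of affine Springer fibers \cite{GKM,Ki}, and the resulting Hilbert series is the one in \cite{CM}. For $n=1$ and $p=0$, compare also \cite{Ca}. The degeneration we use, and the construction of elements along a straight line, are adapted from the theory of Coulomb branches \cite{BFN,We}. The characteristic zero McKay correspondence is used once, in Proposition~\ref{PVan}. As in \cite{Gi}, we work with the normalization of the isospectral Hilbert scheme. We do not decide whether that scheme is itself normal for $0<p\leq d$.

Section~\ref{SPrelim} collects known facts. Section~\ref{SSchur} treats generalized Schur algebras and Koszul duality. The Cohen--Macaulay property is proved in Section~\ref{SCM}, and the Main Theorem and its corollaries in Section~\ref{SMain}.

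\section{Preliminaries}\label{SPrelim}

\subsection{General notation}
The symbol $\kk$ stands for $\Z$ or a field. We write $\La_+(d)$ for the set of partitions $\nu=(\nu_1\geq\dots\geq\nu_d\geq0)$. For such $\nu$, let $\Si_\nu\leq\Si_d$ be its stabilizer, and put $\Des\nu:=\{i<d\mid\nu_i>\nu_{i+1}\}$. For $w\in\Si_d$, put $\Des w:=\{i<d\mid w(i)>w(i+1)\}$.

Let $\kk[\mathbf x]:=\kk[x_1,\dots,x_d]$ and $x_{ij}:=x_i-x_j$. The Schubert polynomial $\mathsf s_w$ is homogeneous of degree $\ell(w)$, and we have, cf.\ \cite{Mac},
\begin{equation}\label{ESchubert}
\kk[\mathbf x]^{\Si_\nu}=\bigoplus_{w\in\Si_d,\ \Des w\subseteq\Des\nu}\kk[\mathbf x]^{\Si_d}\,\mathsf s_w .
\end{equation}

\subsection{Divided powers}
For a free $\Z$-supermodule $M$, let $\Ga^dM:=(M^{\otimes d})^{\Si_d}$, where $\Si_d$ acts with the usual signs. Under the shuffle product $*$, the sum $\bigoplus_d\Ga^dM$ is the tensor product of the divided power algebra on the even part of $M$ and the exterior algebra on the odd part. For purely even $M$, the formation of $\Ga^dM$ commutes with base change, and we use the same notation over a field.

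The next lemma is the Yoneda lemma for strict polynomial functors, see for example \cite[\S2]{Kr}, applied to each factor of $\Z^I$.

\begin{Lemma}\label{LYoneda}
Let $n\geq d$, let $I$ be a finite set, and put $E:=M_n(\Z^I)$. If $U,U'$ are finitely generated projective $E$-modules, then $\Ga^dU$ is a projective $\Ga^dE$-module, and
$\Hom_{\Ga^dE}(\Ga^dU,\Ga^dU')=\Ga^d\Hom_E(U,U')$.
\end{Lemma}

\subsection{Semigroup rings}
Let $\ell_1,\dots,\ell_r$ be integral linear forms on $\Z^N$ whose non-negativity defines a pointed cone of dimension $N$. Let $Q$ be the semigroup of lattice points in this cone. For $D\subseteq\{1,\dots,r\}$, let $N_D\subseteq\kk[Q]$ be the ideal spanned by all $\gamma\in Q$ with $\ell_i(\gamma)>0$ for $i\in D$. The following argument is well known.

\begin{Lemma}\label{LConic}
Let $\kk$ be a field. Suppose that some $v\in\Z^N$ satisfies $\ell_i(v)=-1$ for $i\in D$ and $\ell_i(v)\geq0$ for $i\notin D$. Then $N_D$ is a Cohen--Macaulay module of dimension $N$.
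\end{Lemma}
\begin{proof}
Take a positive integer $q$ larger than every $\ell_i(v)$. A point $\gamma\in\Z^N$ lies in $N_D$ if and only if $q\gamma+v\in Q$. So $N_D$ is a direct summand of $\kk[Q]$, viewed as a module over itself through the finite map $\gamma\mapsto q\gamma$. The ring $\kk[Q]$ is Cohen--Macaulay by \cite{Ho}.
\end{proof}

\subsection{Tilting bundles and Hilbert schemes}\label{SSHilb}
Let $Y$ be projective over a noetherian affine scheme. A vector bundle $\cE$ on $Y$ is a \emph{generator} if $\RHom(\cE,N)=0$ implies $N=0$ for $N\in D_{qc}(Y)$. It is \emph{tilting} if in addition $\Ext^i(\cE,\cE)=0$ for $i>0$. In that case $\RHom(\cE,-)$ is an equivalence from $D^b(\coh Y)$ to the bounded derived category $D^b(\rmod\End\cE)$ of finitely generated right modules, cf.\ \cite[\S7]{HV}.

Let $\pi:X^{[d]}\to X^{(d)}$ be the Hilbert--Chow morphism. It is projective, and it is an isomorphism over the locus of $d$ distinct points. Let $\rho:\tilde X\to X^{[d]}$ be the normalization of $X^{[d]}$ in the function field of $X^d$. It carries an action of $\Si_d$ and an equivariant map $\sigma:\tilde X\to X^d$. Put $\cP:=\rho_*\cO_{\tilde X}$. We use the following facts.
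\begin{enumerate}
\item[(H1)] The scheme $X^{[d]}$ is smooth and irreducible of dimension $2d$. The Hilbert scheme of $\Aff^2_\Z$ is smooth over $\Z$ \cite{Fo}.
\item[(H2)] The cycles supported on exactly $r$ points form a subset of $X^{(d)}$ of dimension $2r$, over which the fibers of $\pi$ have dimension $d-r$ \cite{Ia}.
\item[(H3)] The Hilbert scheme of $\Aff^2_\Q$ has trivial canonical bundle \cite{Be}.
\item[(H4)] If $X=\Aff^2_{\mathbb C}$, then $\cP$ is a vector bundle and $\Ext^i(\cP,\cP)=0$ for $i>0$ \cite{H1,H2,BKR}.
\end{enumerate}
For (H4), note that $\tilde X$ is Haiman's isospectral Hilbert scheme, since the latter is normal over $\mathbb C$, and that the McKay equivalence takes $\cP^\vee$ to the regular module of the skew group algebra.

\section{Generalized Schur algebras}\label{SSchur}
Throughout the section, $n\geq d$.

\subsection{Definition}
For a $\kk$-algebra $A$ which is free over $\kk$, regarded as purely even, put $S^A(n,d):=\Ga^dM_n(A)$. For a graded free abelian group $M=M^0\oplus M^1\oplus M^2$, with parity given by the degree, put
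$$
\tilde\Ga^dM:=\bigoplus_{a+b+c=d}\Ga^aM^0*\Ga^bM^1*(M^2)^{*c}\ \subseteq\ \Ga^dM.
$$
Thus $\bigoplus_d\tilde\Ga^dM$ is the tensor product of the divided power algebra on $M^0$, the exterior algebra on $M^1$ and the symmetric algebra on $M^2$.

Let $Z=Z^0\oplus Z^1\oplus Z^2$ be a graded ring, free of finite rank over $\Z$. Then
$$T^Z(n,d):=\tilde\Ga^dM_n(Z)$$
is a subring of the superalgebra $M_n(Z)^{\otimes d}$ by \cite[Proposition 3.12]{KM1}. It is the generalized Schur algebra of the pair $(Z,Z^0)$. Over a field it is defined by extending scalars.

\subsection{Koszul pairs}
Let $A=\bigoplus_{i\geq0}A^i$ be a graded ring with each $A^i$ free of finite rank over $\Z$, and let $A^*$ be its graded dual. Assume that $Z^0=A^0=\Z^I$ for a finite set $I$.

\begin{Definition}\label{DPair}
We call $(Z,A)$ a \emph{Koszul pair} if the $(Z,A)$-bimodule $K:=Z\otimes_{Z^0}A^*$ has a differential $\partial$ such that:
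\begin{enumerate}
\item[(a)] $\partial$ maps $Z^j\otimes(A^i)^*$ to $Z^{j+1}\otimes(A^{i-1})^*$;
\item[(b)] $\partial(zva)=(-1)^{j}z\,\partial(v)\,a$ for $z\in Z^j$, $v\in K$ and $a\in A$;
\item[(c)] the cohomology of $K$ is $Z^0\otimes_{Z^0}(A^0)^*=\Z^I$.
\end{enumerate}
\end{Definition}

In other words, $Z$ is Koszul, $A$ is its dual, and $K$ is the Koszul complex.

\begin{Example}\label{ExPairs}
(a) The exterior algebra on two generators and $\Z[x,y]$ form a Koszul pair.

(b) Let $e\geq2$. Grade the pair in (a) by $\Z/e$, with $x$ and $y$ in degrees $1$ and $-1$. Taking smash products gives a Koszul pair $(Z_e,A_e)$ with idempotents $1_i$ for $i\in\Z/e$. Here $1_jA_e1_i$ is spanned by the $x^ay^b$ with $a-b\equiv j-i$.

(c) The extended zigzag superalgebra on $e$ vertices \cite{KM2,KW2} is the quadratic dual of the Auslander algebra of $\Z[c]/(c^e)$. Over any field, the almost split sequences give linear resolutions of the simple modules of the Auslander algebra. So this is also a Koszul pair.
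\end{Example}

\subsection{Koszul duality}
Fix a Koszul pair $(Z,A)$, and abbreviate $T:=T^Z(n,d)$ and $S:=S^A(n,d)$. These rings are graded, and $T^0=S^0=\Ga^dM_n(\Z^I)$ is a direct product of tensor products of classical Schur algebras. Below, Ext is taken in graded modules and summed over all degree shifts. For noetherian algebras this is the usual Ext.

\begin{Theorem}\label{TKoszul}
After extending scalars to any field, the following hold.
\begin{enumerate}
\item[{\rm (i)}] The left $T$-module $T^0$ has a linear projective resolution, and there is an isomorphism of graded algebras $\Ext_T^*(T^0,T^0)^{\rm op}\cong S$.
\item[{\rm (ii)}] For the right $S$-module $S^0$, there is an isomorphism of graded algebras $\Ext^*_S(S^0,S^0)\cong T$.
\item[{\rm (iii)}] The algebra $S$ has finite global dimension.
\end{enumerate}
\end{Theorem}
\begin{proof}
We start over $\Z$. Let $M:=M_n(K)=M^0\oplus M^1\oplus M^2$, graded by the degree in $Z$, so that $M^0=M_n(A^*)$. Put $\K:=\tilde\Ga^dM$, and extend $\partial$ to $M^{\otimes d}$ as an odd derivation. Complexes of this shape appear in \cite{Wey}.

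By Definition~\ref{DPair}(c), we can choose splittings
$$M^0=M_n(\Z^I)\oplus C^0,\qquad M^1=\partial C^0\oplus C^1,\qquad M^2=\partial C^1,$$
with $\partial$ injective on $C^0$ and $C^1$. Then $\bigoplus_d\tilde\Ga^dM$ is the tensor product of the divided power algebra on $M_n(\Z^I)$ with one complex for each basis element $v$ of $C^0$ and one for each basis element $w$ of $C^1$. Their differentials are
$$
v^{\otimes a}\mapsto v^{\otimes(a-1)}*\partial v,\qquad w*(\partial w)^{*c}\mapsto(\partial w)^{*(c+1)}.
$$
Each of these complexes is the direct sum of $\Z$ and a contractible complex. Hence $\K$ is stable under $\partial$, and it is the direct sum of $T^0$ and a contractible complex of abelian groups.

Next, multiplication gives an isomorphism $T\otimes_{T^0}\Ga^dM^0\to\K$. Indeed, write the left $M_n(\Z^I)$-module $M^0$ as a direct sum of columns, and decompose both sides by the degree in each column. Each summand involves at most $d\leq n$ columns. So the claim reduces to the case of the regular module $M_n(\Z^I)$, where it reads $T\otimes_{T^0}T^0=T$. Thus $\K$ is a $(T,S)$-bimodule. The map $\partial$ supercommutes with $T$ and commutes with $S$.

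By Lemma~\ref{LYoneda}, each $S^i$ is a finitely generated projective right $S^0$-module, and $\Ga^dM^0=\bigoplus_i\Hom_{S^0}(S^i,S^0)$. Therefore
\begin{equation}\label{EK}
\K=\bigoplus_i T\otimes_{T^0}\Hom_{S^0}(S^i,S^0)=\bigoplus_{j=0}^{2d}\ \bigoplus_i\Hom_{S^0}(S^i,T^j).
\end{equation}
All of this survives extension of scalars, and we now work over a field.

Graded by $i$, the complex $\K$ is a linear projective resolution of $T^0$. Applying $\Hom_T(-,T^0)$ gives $S$ with zero differential. Right multiplication by $s\in S^i$ is a chain map which lifts the class $s$. This proves (i).

Graded by $j$, the complex $\K$ is a finite coresolution of the right $S$-module $S^0$. Its term $\K^j$ is coinduced from the $S^0$-module $T^j$. Coinduction is exact and preserves injectives, so $\Ext_S^r(S^0,\K^j)=\Ext^r_{S^0}(S^0,T^j)$. This is $T^j$ for $r=0$ and zero otherwise. So $\Ext_S^*(S^0,S^0)$ is the cohomology of the part $i=0$ of \eqref{EK}, which is $T$ with zero differential. Left multiplication by $t\in T^j$ is a chain map of degree $j$ which represents the class $t$. This proves (ii).

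The algebra $S^0$ has finite global dimension, since classical Schur algebras are quasi-hereditary. So each $\K^j$ has finite injective dimension over $S$. Hence so does $S^0$, and hence so does every simple $S^0$-module. Thus $\Ext_S^r$ vanishes between graded simple modules for large $r$. Minimal graded resolutions now give (iii).
\end{proof}

\section{The Rees algebras are Cohen--Macaulay}\label{SCM}
In this section $n\geq1$ is arbitrary.

\subsection{The algebras}
Let $R:=\kk[x_1,\dots,x_d,y_1,\dots,y_d]$ and $I_{ij}:=(x_i-x_j,y_i-y_j)$. Put
$$
\cR:=\bigoplus_{m\geq0}\Big(\bigcap_{i<j}I_{ij}^m\Big)t^m\ \subseteq\ R[t].
$$
The group $\Si_d$ permutes the indices and acts on $t$ by the sign. Let $V$ be the free $\kk$-module with basis $1,y^{1/n},\dots,y^{(n-1)/n}$. We identify $R\otimes V^{\otimes d}$ with the ring $\kk[\mathbf x][y_1^{1/n},\dots,y_d^{1/n}]$. Then
$$
\cA:=\cR^{\Si_d}\ \subseteq\ \cB:=(\cR\otimes V^{\otimes d})^{\Si_d}
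$$
are commutative rings graded by $m$. For $n=1$ we have $\cB=\cA$.

Write a non-zero $f\in\cB_m$ as $\sum_\xi c_\xi y^\xi t^m$, with $c_\xi\in\kk[\mathbf x]$ and $\xi\in\frac1n\Z_{\geq0}^d$. The \emph{exponents} of $f$ are the $\xi$ with $c_\xi\neq0$. The \emph{leading term} of $f$ is $c_\xi y^\xi t^m$ for the lexicographically largest exponent $\xi$. The leading terms span an algebra $\lead\cB$. For $\nu\in\La_+(d)$, $m\geq0$ and $i<j$, put
$$
u_{ij}(\nu,m):=\max\Big(0,\ m-\Big\lfloor\frac{\nu_i-\nu_j}n\Big\rfloor\Big),\qquad
b_{\nu,m}:=y^{\nu/n}\,t^m\prod_{i<j}x_{ij}^{u_{ij}(\nu,m)}.
$$
The element $b_{\nu,m}$ is $\Si_\nu$-invariant.

\begin{Theorem}\label{TLead}
The leading terms of the non-zero elements of $\cB_m$ are exactly the elements $g\,b_{\nu,m}$ with $\nu\in\La_+(d)$ and $0\neq g\in\kk[\mathbf x]^{\Si_\nu}$.
\end{Theorem}

The proof is in \S\ref{SSLead}. To construct the required elements, we let $m$ take rational values.

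\subsection{Interpolating modules}
Let $R':=R[y_1^{-1},\dots,y_d^{-1}]$, and keep the notation $I_{ij}$ for the extended ideals. We also allow monomials $y^\xi$ with $\xi\in\Q^d$, and write $\xi_{ij}:=\xi_i-\xi_j$. For $i\neq j$, let $s_{ij}$ be the transposition of $i$ and $j$. For $k\geq0$, set
$$
L_{ij}^k:=\{f\in I_{ij}^k\mid f-(-1)^ks_{ij}f\in x_{ij}I_{ij}^k\}\ \subseteq\ R'.
$$
For integers $a,b$ with $a+b\geq0$, set
$$
L_{ij}(a,b):=\begin{cases}y_i^{(b-a)/2}L_{ij}^k&\text{if $a+b=2k$},\\ I_{ij}^k&\text{if $a+b=2k+1$}.\end{cases}
$$

\begin{Lemma}\label{LRankOne}
\begin{enumerate}
\item[{\rm (i)}] $L_{ij}(a,b)$ is a $\kk[\mathbf x]$-submodule of $R'$. If $\{i',j'\}\neq\{i,j\}$ is another pair, then $x_{i'j'}$ acts injectively on $R'/L_{ij}(a,b)$.
\item[{\rm (ii)}] Suppose that $|a-a'|+|b-b'|=1$ and $a'+b'\geq0$. If $a+b$ is even, then $L_{ij}(a,b)\subseteq L_{ij}(a',b')$. If $a+b$ is odd, then $x_{ij}L_{ij}(a,b)\subseteq L_{ij}(a',b')$.
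\end{enumerate}
\end{Lemma}
\begin{proof}
We drop the indices on $I$, $L$ and $s$.

(i) Since $x_{ij}$ divides $h-sh$ for $h\in\kk[\mathbf x]$, the map
$$I^k\to R'/x_{ij}I^k,\qquad f\mapsto f-(-1)^ksf$$
is $\kk[\mathbf x]$-linear. Its kernel is $L^k$. The element $x_{i'j'}$ acts injectively on $R'/I^k$, because each $I^r/I^{r+1}$ is free over $R'/I$. It also acts injectively on $R'/x_{ij}R'$. So it does on $R'/x_{ij}I^k$, hence on $I^k/L^k$, hence on $R'/L^k$.

(ii) The even case follows from $L^k\subseteq I^k$. For the odd case we need $x_{ij}I^k\subseteq L^k\cap L^{k+1}$. Let $f\in I^k$. Then
\begin{align*}
x_{ij}f-(-1)^ks(x_{ij}f)&=x_{ij}\big(f+(-1)^ksf\big)\in x_{ij}I^k,\\
x_{ij}f-(-1)^{k+1}s(x_{ij}f)&=x_{ij}\big(f-(-1)^ksf\big)\in x_{ij}I^{k+1}.
\end{align*}
The last inclusion holds because $s$ acts on $I^k/I^{k+1}$ by $(-1)^k$.
\end{proof}

For $\xi\in\Q^d$ and $\psi\in\Q_{\geq0}$, define
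$$
M(\xi,\psi):=y^\xi\bigcap_{i<j}L_{ij}\big(\lceil\psi+\xi_{ij}\rceil,\lceil\psi-\xi_{ij}\rceil\big).
$$
The module $L^k_{ij}$ is stable under $s_{ij}$-invariant Laurent monomials in the $y$'s. It follows that $L_{ij}(a,b)=L_{ji}(b,a)=y_iL_{ij}(a+1,b-1)$. Therefore $M(\xi,\psi)$ depends only on $\psi$ and $\xi+\Z^d$, and $wM(\xi,\psi)=M(w\xi,\psi)$ for $w\in\Si_d$.

Let $W(\xi)\leq\Si_d$ be the stabilizer of $\xi+\Z^d$. Let $\delta(\xi)$ be the product of the $x_{ij}$ over all $i<j$ with $\xi_{ij}\in\Z$.

\begin{Lemma}\label{LDem}
Let $k:=\lceil\psi\rceil$. Then $M(\xi,\psi)$ is stable under the operator
$$
D_{\xi,k}:\ f\mapsto\sum_{w\in W(\xi)}\operatorname{sgn}(w)^k\,w\big(f/\delta(\xi)\big).
$$
\end{Lemma}
\begin{proof}
This is the longest divided difference operator for the action of $W(\xi)$ twisted by $\operatorname{sgn}^k$. So it is a composition of operators
$$f\mapsto f':=\big(f-(-1)^ks_{ij}f\big)/x_{ij}\qquad(\xi_{ij}\in\Z).$$
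Let $f\in M(\xi,\psi)$. The condition on $f$ for the pair $\{i,j\}$ says that $f$ lies in $L^k_{ij}$ times an $s_{ij}$-invariant monomial. So $f'\in y^\xi I_{ij}^k$. As $s_{ij}f'=(-1)^kf'$, the element $f'$ satisfies the same condition. Moreover, $x_{ij}f'\in M(\xi,\psi)$, since $s_{ij}$ preserves $M(\xi,\psi)$. By Lemma~\ref{LRankOne}(i), $f'$ satisfies the conditions for all other pairs.
\end{proof}

\subsection{The leading terms}\label{SSLead}
\begin{proof}[Proof of Theorem~\ref{TLead}]
Let $f\in\cB_m$ have leading term $c\,y^\xi t^m$. The set of exponents of $f$ is $\Si_d$-stable, so $\xi=\nu/n$ with $\nu\in\La_+(d)$. Fix $i<j$ and put $u:=y_j/y_i$. The terms of $f$ involving the monomials $y^\xi u^r$, for $r\in\Z$, add up to $y^\xi h(u)t^m$ with $h\in\kk[\mathbf x][u^{\pm1}]$. Since $I_{ij}R'=(x_{ij},u-1)$, we have $h\in(x_{ij},u-1)^m$.

If $r<0$ or $r>\xi_{ij}$, the decreasing rearrangement of the exponent of $y^\xi u^r$ strictly dominates $\xi$, so this monomial does not occur. Thus $h$ is a polynomial of degree at most $\lfloor\xi_{ij}\rfloor$. Expanding it in powers of $u-1$, we see that it is divisible by $x_{ij}^{u_{ij}(\nu,m)}$. So is $c=h(0)$. Hence the leading term is $g\,b_{\nu,m}$ with $g\in\kk[\mathbf x]$. The polynomial $g$ is $\Si_\nu$-invariant because $f$ and $b_{\nu,m}$ are.

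Conversely, fix $\nu$, $m$ and $0\neq g\in\kk[\mathbf x]^{\Si_\nu}$. Put $\xi:=\nu/n$, and let $\Pi$ be the convex hull of $\Si_d\xi$. For rational $\tau\in[0,1]$ and $i<j$, put
$$
a_{ij}(\tau):=\lceil\tau(m+\xi_{ij})\rceil,\quad b_{ij}(\tau):=\lceil\tau(m-\xi_{ij})\rceil,\quad
q_{ij}(\tau):=\Big\lfloor\frac{|a_{ij}(\tau)|+|b_{ij}(\tau)|}2\Big\rfloor.
$$
Let $\Theta$ be the finite set consisting of $0$, $1$ and all $\tau\in[0,1]$ for which some $\tau\xi_{ij}$ is a positive integer. By induction on $\tau\in\Theta$, we construct $f_\tau\in M(\tau\xi,\tau m)$ whose exponents lie in $\tau\Pi$ and in which $y^{\tau\xi}$ has coefficient
\begin{equation}\label{ECoeff}
g\prod_{i<j}x_{ij}^{\,q_{ij}(\tau)-\lfloor\tau\xi_{ij}\rfloor}.
\end{equation}

Take $f_0:=g$. Let $\tau<\tau'$ be consecutive elements of $\Theta$, and put
$$
f':=f_\tau\ y^{(\tau'-\tau)\xi}\prod_{i<j}x_{ij}^{\,q_{ij}(\tau')-q_{ij}(\tau)}.
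$$
We can pass from $(a_{ij},b_{ij})(\tau)$ to $(a_{ij},b_{ij})(\tau')$ in unit steps, changing the first entry first, so that every step raises $|a|+|b|$ by one. The quantity $\lfloor(|a|+|b|)/2\rfloor$ rises exactly at the steps which start with $a+b$ odd. So Lemma~\ref{LRankOne} gives $f'\in M(\tau'\xi,\tau'm)$.

The exponents of $f'$ lie in $\tau\Pi+(\tau'-\tau)\xi$. This subset of $\tau'\Pi$ contains no vertex of $\tau'\Pi$ other than $\tau'\xi$. Let $c$ be the coefficient of $y^{\tau'\xi}$ in $f'$, and put $k:=\lceil\tau'm\rceil$. The power of $x_{ij}$ in $c/g$ depends only on $\xi_{ij}$, and equals $k$ when $\xi_{ij}=0$. So $\Si_\nu$ acts on $c$ by $\operatorname{sgn}^k$.

Let $\delta_\nu$ be the product of the $x_{ij}$ with $i<j$ and $\nu_i=\nu_j$. Let $\kappa$ be the staircase monomial for $\Si_\nu$, so that $\sum_{w\in\Si_\nu}w(\kappa/\delta_\nu)=1$. Define
$$f_{\tau'}:=D_{\tau'\xi,k}(\kappa f').$$
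By Lemma~\ref{LDem} it lies in $M(\tau'\xi,\tau'm)$, and its exponents lie in $\tau'\Pi$. Only the elements $w\in\Si_\nu$ contribute to its coefficient of $y^{\tau'\xi}$, which is therefore $c\,\delta_\nu/\delta(\tau'\xi)$. The factors of $\delta(\tau'\xi)/\delta_\nu$ are the $x_{ij}$ with $\tau'\xi_{ij}\in\Z_{>0}$. These are exactly the pairs for which $\lfloor\tau\xi_{ij}\rfloor$ rises by one. This proves \eqref{ECoeff} for $\tau'$.

Finally, $q_{ij}(1)=\max(m,\lfloor\xi_{ij}\rfloor)$, so $f_1t^m$ has leading term $g\,b_{\nu,m}$. It is $W(\xi)$-invariant by construction. It lies in $y^\xi t^m\bigcap I_{ij}^m$, and its exponents are non-negative. Since each $y_r$ acts injectively on $R/I_{ij}^m$, it lies in $\cR\otimes V^{\otimes d}$. The sum of its translates over $\Si_d/W(\xi)$ is an element of $\cB_m$ with the same leading term.
\end{proof}

Let $Q$ be the semigroup of all tuples $(\nu,m,(u_{ij})_{i<j})$ of integers satisfying
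\begin{equation}\label{EQ}
\nu_1\geq\dots\geq\nu_d\geq0,\qquad m\geq0,\qquad u_{ij}\geq0,\qquad nu_{ij}\geq nm-\nu_i+\nu_j.
\end{equation}
The last two conditions say that $u_{ij}\geq u_{ij}(\nu,m)$. Let $P\subseteq\cA_0$ be the polynomial ring generated by the elementary symmetric polynomials in the $x$'s and those in the $y$'s. An \emph{alternant} is a determinant $\det(x_i^{a_j}y_i^{b_j})_{i,j}$.

\begin{Corollary}\label{CBasic}
\begin{enumerate}
\item[{\rm (i)}] The formation of $\cB$ commutes with base change from $\Z$ to a field.
\item[{\rm (ii)}] $\cB_0$ is a free $P$-module of finite rank.
\item[{\rm (iii)}] $\cA_1$ is spanned by the alternants times $t$, and $\cA_m=(\cA_1)^m$ for $m\geq1$.
\item[{\rm (iv)}] The algebras $\lead\cB$ and $\cB$ are finitely generated, and $\cB$ is finite over $\cA$.
\end{enumerate}
\end{Corollary}
\begin{proof}
The lexicographic order is a well-order, so bases and generating sets lift from leading terms. Part (i) follows at once. For (ii), use \eqref{ESchubert} and note that the elementary symmetric polynomials in the $y$'s have leading terms $y_1\cdots y_i$.

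For (iii), take $n=1$. The leading terms of alternants are, up to sign, $b_{\nu,1}/t$ times products of Schur polynomials. These products span $\kk[\mathbf x]^{\Si_\nu}$, which gives the first claim. Next, write $\nu=\mu^0+\dots+\mu^{m-1}$ with $\mu^r_i:=\lfloor(\nu_i+r)/m\rfloor$. For $i<j$, there are exactly $u_{ij}(\nu,m)$ values of $r$ with $\mu^r_i=\mu_j^r$. Hence $b_{\nu,m}=\prod_rb_{\mu^r,1}$. The ring $\kk[\mathbf x]^{\Si_\nu}$ is generated by the symmetric polynomials in $x_1,\dots,x_i$ for $i\in\Des\nu\cup\{d\}$, and so by the rings $\kk[\mathbf x]^{\Si_{\mu^r}}$. This gives the second claim.

For (iv), the algebra $C:=\bigoplus\kk[\mathbf x]b_{\nu,m}$ is generated over $\kk[\mathbf x]$ by finitely many $b_{\nu,m}$, because $Q$ is finitely generated. We have $b_{\nu,m}^n\in\kk[\mathbf x]b_{n\nu,nm}$ and $b_{n\nu,nm}\in\lead\cA$. So $C$ is finite over the subalgebra of $\lead\cA$ generated by $\kk[\mathbf x]^{\Si_d}$ and finitely many $b_{n\nu,nm}$. Hence so is $\lead\cB\subseteq C$, and we lift generators.
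\end{proof}

\subsection{The filtration}
\begin{Theorem}\label{TCM}
If $\kk$ is a field, then $\cB$ is a Cohen--Macaulay ring.
\end{Theorem}
\begin{proof}
The algebra $\lead\cB$ is obtained from $\cB$ by passing to the associated graded algebra $d$ times, for the degrees in $y_1,\dots,y_d$. So it suffices to show that $\lead\cB$ is Cohen--Macaulay.

By Theorem~\ref{TLead} and \eqref{ESchubert}, $\lead\cB$ is free over $\kk[\mathbf x]^{\Si_d}$. So it suffices to treat its quotient $\bar B$ by the elementary symmetric polynomials in the $x$'s. This quotient has the basis
$$\{\mathsf s_wb_{\nu,m}\mid \Des w\subseteq\Des\nu\}.$$
Let $F_r\subseteq\bar B$ be spanned by the basis elements with $\ell(w)\geq r$. Equivalently, $F_r$ is spanned by the images of all $g\,b_{\nu,m}$ with $g\in\kk[\mathbf x]^{\Si_\nu}$ homogeneous of degree at least $r$. We have $b_{\nu,m}b_{\nu',m'}=h\,b_{\nu+\nu',m+m'}$ for a homogeneous polynomial $h$. Here $h=1$ if
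$$u_{ij}(\nu,m)+u_{ij}(\nu',m')=u_{ij}(\nu+\nu',m+m')\qquad\text{for all $i<j$},$$
and $h$ has positive degree otherwise. So the $F_r$ form a finite filtration by ideals.

Let $U_{ij}\in\kk[Q]$ correspond to the unit vector in the coordinate $u_{ij}$, and let $\mathfrak u$ be the ideal generated by all $U_{ij}$. For $D\subseteq\{1,\dots,d-1\}$, let $N_D\subseteq\kk[Q]$ be spanned by the points with $D\subseteq\Des\nu$. It is free over $\kk[U_{ij}\mid i<j]$, with a basis consisting of the points $(\nu,m,(u_{ij}(\nu,m)))$ that lie in it. Comparing multiplication rules, we get
$$
\bar B/F_1\cong\kk[Q]/\mathfrak u,\qquad F_r/F_{r+1}\cong\bigoplus_{\ell(w)=r}N_{\Des w}/\mathfrak uN_{\Des w}.
$$

Lemma~\ref{LConic} applies to $N_D$ and the inequalities \eqref{EQ}. For $v$, take $m=\nu_d=0$, let $\nu_i-\nu_{i+1}$ be $-1$ for $i\in D$ and $0$ otherwise, and take all $u_{ij}$ large. The $U_{ij}$ form a regular sequence on $N_D$. So $N_D/\mathfrak uN_D$ is Cohen--Macaulay of dimension $d+1$. As this dimension does not depend on $D$, the ring $\bar B$ is Cohen--Macaulay.
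\end{proof}

\section{Hilbert schemes are derived equivalent to Schur algebras}\label{SMain}

\subsection{The bundle}
Let $H$ be the Hilbert scheme of $d$ points of $\Aff^2_\kk$, so that $\pi$ maps $H$ to $\Spec\cA_0$. The next lemma is known, cf.\ \cite{H1,RS}, once Corollary~\ref{CBasic}(iii) is available.

\begin{Lemma}\label{LProj}
We have $H=\Proj\cA$.
\end{Lemma}
\begin{proof}
The tautological bundle on $H$ is a quotient of $\kk[x,y]\otimes\cO_H$. So its determinant $\cO(1)$ is generated by $\bigwedge^d\kk[x,y]=\cA_1$. The map $\cA_1\to H^0(H,\cO(1))$ is $\cA_0$-linear, as one checks on the dense locus of distinct points. The resulting morphism $H\to\mathbb P_{\cA_0}(\cA_1)$ is proper, and it is a monomorphism by the Pl\"ucker embedding. So it is a closed immersion. Its image and $\Proj\cA$ are integral closed subschemes with the same generic point.
\end{proof}

Let $\cE$ be the coherent sheaf on $H$ associated with the graded $\cA$-module $\cB$. The algebra
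$$S:=S^{\kk[x,y]}(n,d)=\big(R\otimes(\End V)^{\otimes d}\big)^{\Si_d}$$
acts on $\cE$. It is free over $P$, by Corollary~\ref{CBasic}(ii) with $n^2$ in place of $n$.

The ring $\cR=\bigcap R[I_{ij}t]$ is normal. It is finite over $\cA$, being a direct summand of $\cB$ for $n=d$. So for $X=\Aff^2_\F$ we have $\Proj\cR=\tilde X$, and
\begin{equation}\label{EEP}
\cE=(\cP\otimes V^{\otimes d})^{\Si_d}.
\end{equation}

\begin{Proposition}\label{PBundle}
The sheaf $\cE$ is a vector bundle of rank $n^d$, and $\End\cE=S$.
\end{Proposition}
\begin{proof}
Over a field, $\cE$ is a maximal Cohen--Macaulay sheaf, by Theorem~\ref{TCM} and Corollary~\ref{CBasic}(iii),(iv). Since $H$ is smooth, $\cE$ is locally free. Its generic rank is $n^d$. Over $\Z$, Corollary~\ref{CBasic}(i) now shows that all fibers of $\cE$ have dimension $n^d$. As $H$ is reduced, $\cE$ is locally free.

The map $S\to\End\cE$ is an isomorphism over the locus of distinct points, by Galois descent. The complement of this locus in $\Spec\cA_0$ has codimension at least two. Since $S$ is $P$-free and $\End\cE$ is torsion-free, the map is an isomorphism.
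\end{proof}

\subsection{The case of the plane}
The scheme $H_\Z$ is regular, and its closed fibers over $\Z$ are integral principal divisors. So (H3) implies that $\omega_{H/\kk}$ is trivial. The morphism $H\to\Spec P$ is projective, and both schemes are smooth of dimension $2d$ over $\kk$. By Grothendieck duality,
\begin{equation}\label{EDual}
\RHom_P\big(\RHom_H(N,N'),P\big)\cong\RHom_H(N',N)\qquad(N,N'\in D^b(\coh H)).
\end{equation}

\begin{Proposition}\label{PVan}
We have $\Ext^i_H(\cE,\cE)=0$ for all $i>0$.
\end{Proposition}
\begin{proof}
Since $S$ is free over $\kk$, base change reduces us to $\kk=\Z$. Suppose that the claim fails, and let $\mathfrak p\subset P$ be a minimal prime of the support of $\bigoplus_{i>0}\Ext^i(\cE,\cE)$. By (H4) and \eqref{EEP}, $\mathfrak p$ contains a prime number. Let its height be $c+1$, so that $\dim P/\mathfrak p=2d-c$. By (H2), the fiber of $H$ over $\mathfrak p$ has dimension at most $c/2$.

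Let $C:=\RHom(\cE,\cE)_{\mathfrak p}$, and write $\vee$ for the derived dual over $P_{\mathfrak p}$. Then $H^j(C)=0$ for $j>c/2$, and $C\cong C^\vee$ by \eqref{EDual}. Let $C':=\tau_{\geq1}C$. Its cohomology has finite length, and $H^i(C')\neq0$ for some $1\leq i\leq c/2$. By local duality, $H^j(C'^\vee)\neq0$ for $j:=c+1-i$. Note that $j\geq c/2+1\geq2$.

In the triangle $C'^\vee\to C^\vee\to S_{\mathfrak p}^\vee$, the last term is concentrated in degree zero, as $S$ is $P$-free. Hence $H^j(C)\cong H^j(C'^\vee)\neq0$. This contradicts $j>c/2$.
\end{proof}

The last step uses the Calabi--Yau property in the manner of \cite{BKR,BK}.

\begin{Theorem}\label{TPlane}
If $n\geq d$, then $\cE$ is a tilting bundle on $H$.
\end{Theorem}
\begin{proof}
It remains to prove that $\cE$ is a generator. Suppose first that $\kk$ is a field. Let $\langle\cE\rangle\subseteq D^b(\coh H)$ be the thick subcategory generated by $\cE$. By Theorem~\ref{TKoszul}(iii) and Example~\ref{ExPairs}(a), $S$ has finite global dimension. So for each $m\in\Z$, the object $N':=\RHom(\cE,\cO(m))\otimes^L_S\cE$ lies in $\langle\cE\rangle$. By Proposition~\ref{PVan}, the cone $N''$ of $N'\to\cO(m)$ satisfies $\RHom(\cE,N'')=0$.

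By \eqref{EDual}, also $\RHom(N'',\cE)=0$, so $\cO(m)\cong N'\oplus N''$. The object $\cO(m)$ is indecomposable. Moreover, $\Hom(\cE,\cO(m))\neq0$, because $\pi$ is birational with affine target. Hence $N''=0$. Thus $\langle\cE\rangle$ contains every $\cO(m)$, and $\cE$ is a generator.

Now let $\kk=\Z$ and $\RHom(\cE,N)=0$. By the case of a field, the derived base change of $N$ to every prime field is zero. So $N=0$.
\end{proof}

This proves part (iii) of the Main Theorem.

\subsection{The case of an arbitrary surface}
Let $X$ be a smooth irreducible quasi-projective surface over $\F$, and let $q:X^d\to X^{(d)}$ be the quotient map. Recall $\rho$ and $\sigma$ from \S\ref{SSHilb}. For a quasi-coherent sheaf $\cF$ and a vector bundle $\cT$ on $X$, put
$$
\Ga^d\cF:=(q_*\cF^{\boxtimes d})^{\Si_d},\qquad \cT^{\{d\}}:=(\rho_*\sigma^*\cT^{\boxtimes d})^{\Si_d}.
$$
These are sheaves on $X^{(d)}$ and $X^{[d]}$, respectively. The sets $U^{(d)}$, for $U\subseteq X$ affine open, cover $X^{(d)}$, and $(\Ga^d\cF)(U^{(d)})=\Ga^d(\cF(U))$. In particular, $\cS(n,d)=\Ga^dM_n(\cO_X)$.

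\begin{Proposition}\label{PLocal}
The sheaf $\cT^{\{d\}}$ is a vector bundle, and the natural map
$$\Ga^d\sEnd\cT\to R\pi_*\sEnd\cT^{\{d\}}$$
is an isomorphism. If $\cT$ has rank at least $d$, then $\cT^{\{d\}}$ is a tilting bundle over every affine open subset of $X^{(d)}$.
\end{Proposition}
\begin{proof}
Fix a cycle in $X^{(d)}$. Choose an affine open neighborhood $U$ of its support on which $\cT$ is trivial, and an \'etale map $U\to\Aff^2$ which is injective on the support. Such a map exists after shrinking $U$: prescribe the first jets of two functions at these points. On a small affine neighborhood of the cycle, the map $U^{(d)}\to(\Aff^2)^{(d)}$ is \'etale, and $X^d$ and $X^{[d]}$ are pulled back from the plane.

Normalization, invariants and $R\pi_*$ commute with \'etale base change. So over this neighborhood, $\cT^{\{d\}}$ is the pull-back of the bundle \eqref{EEP}. The pull-back of a generator along an affine morphism is a generator. All claims are local on $X^{(d)}$, so they follow from Propositions~\ref{PBundle} and~\ref{PVan} and Theorem~\ref{TPlane}.
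\end{proof}

\begin{proof}[Proof of parts {\rm (i)} and {\rm (ii)} of the Main Theorem]
Put $\cE:=(\cO_X^{\oplus n})^{\{d\}}$. The functor $R\pi_*\sHom(\cE,-)$ takes values in complexes of right $\cS(n,d)$-modules. Its left adjoint is the derived tensor product with $\cE$. Both functors commute with restriction to affine open subsets of $X^{(d)}$, where they are inverse equivalences by Proposition~\ref{PLocal}. This proves (i).

For (ii), let $\cT$ be the direct sum of $n$ copies of the given tilting bundle. We show that $\cT^{\{d\}}$ has the required properties. The sheaf $\cF:=\sEnd\cT$ has no higher cohomology, and $H^0(X,\cF)=M_n(A)$.

We compute the cohomology of $\Ga^d\cF$ as in Deligne's symmetric K\"unneth formula \cite[\S5.5]{De}. Let $\mathcal C^\bullet$ be the cosimplicial \v Cech resolution of $\cF$ for a finite affine cover of $X$. If $U\subseteq X$ is affine open or $U=X$, then the cosimplicial vector space $\mathcal C^\bullet(U)$ is homotopy equivalent to the constant one $\cF(U)$. Any functor preserves cosimplicial homotopies. So $\Ga^d\mathcal C^\bullet$ is a resolution of $\Ga^d\cF$. Each of its terms is pushed forward from the symmetric power of an affine scheme, so it is acyclic with global sections $\Ga^d(\mathcal C^i(X))$. With Proposition~\ref{PLocal}, this gives
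$$
\RHom(\cT^{\{d\}},\cT^{\{d\}})=R\Ga(X^{(d)},\Ga^d\cF)=\Ga^dM_n(A)=S^A(n,d).
$$

It remains to prove that $\cT^{\{d\}}$ is a generator. Let $\cL$ be an ample line bundle on $X$. Then $\mathcal M:=\Ga^d\cL$ is an ample line bundle on $X^{(d)}$. For large $m$ we have $\Ext^{>0}(\cT,\cL^m)=0$, so $(\cL^m)^{\oplus n}$ has a left resolution by finite direct sums of copies of $\cT$. The Dold--Kan correspondence turns it into a simplicial resolution, which is a homotopy equivalence over every affine open subset of $X$. Applying the functor $(-)^{\{d\}}$, we obtain a left resolution of
$$((\cL^m)^{\oplus n})^{\{d\}}=\cE\otimes\pi^*\mathcal M^m$$
by bundles of the form $(\cT^{\oplus r})^{\{d\}}$.

Decompose such a bundle by the degree in each copy of the original tilting bundle. Each summand involves at most $d\leq n$ copies, so it is a summand of $\cT^{\{d\}}$. Hence, if $\RHom(\cT^{\{d\}},N)=0$, then
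$$\RHom\big(\mathcal M^m,R\pi_*\sHom(\cE,N)\big)=0\qquad\text{for all large $m$}.$$
These powers of $\mathcal M$ generate $D_{qc}(X^{(d)})$. So $R\pi_*\sHom(\cE,N)=0$, and $N=0$ by Proposition~\ref{PLocal}.
\end{proof}

\subsection{Exceptional collections and blocks}
\begin{Corollary}\label{CPlane}
In every characteristic, $(\mathbb P^2)^{[d]}$ has a full exceptional collection indexed by the triples of partitions of total size $d$.
\end{Corollary}
\begin{proof}
Let $A$ be the endomorphism algebra of Beilinson's tilting bundle $\cO\oplus\cO(1)\oplus\cO(2)$. It is directed and defined over $\Z$, so it is based quasi-hereditary. By \cite[Theorem 6.6]{KM2}, $S^A(d,d)$ is quasi-hereditary, with standard modules indexed by the given triples. The standard modules form a full exceptional collection. Now apply part (ii) of the Main Theorem.
\end{proof}

\begin{Corollary}\label{CBlocks}
Let $e\geq2$ and $n\geq d$. Let $X$ be the minimal resolution of the singularity of type $A_{e-1}$ over $\F$, and let $Z$ be the zigzag superalgebra of type $A_{e-1}$. There is an object $\mathcal G\in D^b(\coh X^{[d]})$ with
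$$\Ext^*(\mathcal G,\mathcal G)\cong \F\otimes T^Z(n,d)$$
as graded algebras. Consequently, every weight $d$ block of an Iwahori--Hecke algebra of a symmetric group over $\F$ with quantum characteristic $e$ is derived equivalent to the algebra $\Ext^*(\mathcal G,\mathcal G)$, and RoCK blocks are Morita equivalent to it. For $e=p$ this includes the blocks of symmetric groups.
\end{Corollary}
\begin{proof}
In every characteristic, $X$ has a tilting bundle which is a sum of $e$ line bundles, see \cite[\S3]{VdB}. Its endomorphism algebra is that of $\F[x,y]$ as a module over $\F[x^e,xy,y^e]$. This is $\F\otimes A_e$, in the notation of Example~\ref{ExPairs}(b).

Let $f:=\sum_{i\neq0}1_i$. After changing the signs of some basis elements, $fZ_ef$ becomes the zigzag superalgebra $Z$. View $f$ as a scalar matrix, and put $\eta:=f^{\otimes d}$. Then $\eta\,T^{Z_e}(n,d)\,\eta=T^Z(n,d)$. Let $S:=\F\otimes S^{A_e}(n,d)$, and let $\mathcal G$ correspond to the right $S$-module $\eta S^0$ under part (ii) of the Main Theorem. Since $S$ is noetherian, Theorem~\ref{TKoszul}(ii) gives the isomorphism.

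The algebra $T^Z(n,d)$ is Turner's double \cite{EK1,KM1}. Over $\F$ it is Morita equivalent to the RoCK blocks of weight $d$ by \cite{EK2}. Blocks of equal weight are derived equivalent by \cite{CR}.
\end{proof}

\end{document}
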